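\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\M}{\mathcal M}
\newcommand{\m}{\mathfrak m}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}

\title{Surfaces with $p_g=2$ and $K^2=3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the minimal complex surfaces of general type with $p_g=2$ and $K^2=3$ form a single family: their moduli space is irreducible, rational and $24$-dimensional. As a consequence, all of them are simply connected. The proof describes the canonical ring by nine explicit equations whenever the canonical model has only finitely many canonical base points.
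\end{abstract}

\section{Introduction}

Minimal complex surfaces of general type with given geometric genus $p_g$ and canonical self-intersection $K^2$ are parametrized by a quasi-projective moduli space \cite{Gie}. To classify them one has to find the components of this space, and this has been done for few values of the invariants.

Noether's inequality says that $K^2\geq 2p_g-4$, and Horikawa \cite{Hor} described the surfaces with $K^2\leq 2p_g-2$. On the next line $K^2=2p_g-1$, the case $p_g=1$ was classified by Catanese \cite{Cat79}, and the case $p_g=4$ is the subject of Bauer's memoir \cite{Bau}. Among the invariants with $p_g\geq 2$ and $K^2\leq 3$, the only pair outside Horikawa's range is $p_g=2$, $K^2=3$.

Here the canonical ring has codimension at least $4$, so the classical structure theorems for Gorenstein rings do not apply. Reid \cite{Rei78} classified those surfaces that carry a free action of $\mathbb Z/3$. They are the covers of the $\mathbb Z/3$-Godeaux surfaces, and have $8$ moduli. He later obtained them as sections of a key variety constructed by unprojection \cite{Rei13}, and Coughlan and Urz\'ua \cite{CU} proved that they are simply connected. The surfaces with a genus $2$ fibration can be described by the structure theorem of Catanese and Pignatelli \cite{CP}. As far as we know, without such extra hypotheses neither the number of components nor the possible fundamental groups have been determined.

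In this paper we treat all surfaces with $p_g=2$ and $K^2=3$. We prove that their moduli space is irreducible of dimension $24$ (Theorem \ref{ThmModuli}) and rational (Theorem \ref{ThmRational}). Thus each of them is deformation equivalent to the universal cover of a $\mathbb Z/3$-Godeaux surface, and is simply connected (Corollary \ref{CorTop}).

Like Catanese and Debarre \cite{CD}, we study the canonical ring as a self-dual module over a weighted polynomial ring. Except for some genus $2$ fibrations, it is free of rank $6$. Its multiplication is given by $16$ polynomials, subject to the $10$ quadratic equations of the spinor tenfold. We write these equations in a form with an $\mathrm{SL}_4$ symmetry, which allows us to solve them on the main stratum and to bound the dimension of all the others. The small strata are then discarded with Kuranishi's lower bound on the number of moduli, as Dias and Rito \cite{DR} do for $\mathbb Z/2$-Godeaux surfaces. For rationality we restrict the ring to the base points of the canonical pencil and then extend it, using Reid's infinitesimal point of view \cite{Rei90}.

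The link between algebras of rank $6$ and the spinor tenfold is known. Dias \cite{Dias} found it, by a computer calculation, for Gorenstein covers with direct image $\OO\oplus M\oplus M\oplus\wedge^2M$. The same variety occurs in the work of Ranestad and Schreyer \cite{RS} on apolar schemes of length $6$. Section \ref{Six} proves by hand the version that we need. None of our arguments uses a computer.

\section{Known results}\label{Known}

Throughout, $S$ is a minimal complex surface of general type with $p_g=2$ and $K^2=3$. Its canonical ring and canonical model are
$$R=\bigoplus_{n\geq0}H^0(S,nK_S),\qquad X=\Proj R,$$
and $\M$ is the moduli space of these surfaces, with its reduced structure. We use the following facts.

\begin{itemize}
\item[(1)] Irregular minimal surfaces of general type satisfy $K^2\geq 2p_g$ \cite{Deb}. Hence $q(S)=0$, $\chi(\OO_S)=3$ and $\dim R_n=3+3\binom n2$ for $n\geq2$. Since $H^1(X,nK_X)=0$ for all $n$, the domain $R$ is Gorenstein with $\omega_R\cong R(1)$ (see \cite{GW}). Its Hilbert series is
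$$\frac{1+2t^2+2t^3+t^5}{(1-t)^2(1-t^2)}.$$

\item[(2)] The system $|2K_S|$ has no base points. This holds for every regular minimal surface of general type with $p_g>0$ \cite{Fra}.

\item[(3)] By Kuranishi's theorem, every irreducible component of $\M$ has dimension at least $10\chi-2K^2=24$ (see \cite{Cat84}).

\item[(4)] Godeaux surfaces with torsion group $\mathbb Z/3$ exist, and their \'etale triple covers have $p_g=2$, $K^2=3$ \cite{Rei78}. These covers are simply connected \cite[Theorem 1.1]{CU}.

\item[(5)] Let $f:S\to\PP^1$ be a genus $2$ fibration and $V_n=f_*\omega_{S/\PP^1}^{\otimes n}$. The following is in \cite[Section 4]{CP}, see in particular Theorem 4.13 there. There are an effective divisor $\tau$ on $\PP^1$ and an exact sequence
$$0\to S^2V_1\to V_2\to\OO_\tau\to0,$$
with $\chi(\OO_S)=\deg V_1-1$ and $K_S^2=2\deg V_1+\deg\tau-8$. Its class
$\xi\in\Ext^1(\OO_\tau,S^2V_1)/\Aut(\OO_\tau)$
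determines a map $Q:(\det V_1)^2\to S^2V_2$. The relative bicanonical map is a morphism from $S$ onto the conic bundle $\{Q=0\}\subset\PP(V_2)$, whose general fibre is smooth. Define $\mathcal A_6$ by
$$0\to(\det V_1)^2\otimes V_2\xrightarrow{\ Q\ }S^3V_2\to\mathcal A_6\to0.$$
Then $f$ is determined by $V_1,\tau,\xi$ and an element
$$w\in\PP H^0\left(\mathcal A_6\otimes(\det V_1\otimes\OO(\tau))^{-2}\right),$$
and this correspondence is compatible with flat families.
\end{itemize}

\section{Algebras of rank six}\label{Six}

In this section $A$ is any commutative $\C$-algebra. A \emph{framed algebra} over $A$ is a commutative $A$-algebra $R$, free of rank $6$, together with:
\begin{itemize}
\item an $A$-linear map $\lambda:R\to A$ such that $\lambda(1)=0$ and the bilinear form $\langle r,r'\rangle=\lambda(rr')$ is unimodular;
\item elements $u_0,u_1,v_0,v_1$ (the \emph{frame}), killed by $\lambda$ and by the trace $\Tr:R\to A$, such that
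$$\langle u_i,u_j\rangle=\langle v_i,v_j\rangle=0,\qquad\langle u_i,v_j\rangle=j-i.$$
\end{itemize}

Let $W$ be the span of the frame, so that $R=W\oplus W^\perp$ and $1\in W^\perp$. The map $\lambda$ is surjective, so there is $s\in W^\perp$ with $\lambda(s)=1$. After subtracting $\frac12\lambda(s^2)$ from $s$, we have $\langle s,s\rangle=0$. Then
$$1,u_0,u_1,v_0,v_1,s\qquad\text{and}\qquad s,v_1,-v_0,-u_1,u_0,1$$
are dual bases of $R$. Thus every $r\in R$ satisfies
\begin{equation}\label{expand}
r=\lambda(rs)+\lambda(rv_1)u_0-\lambda(rv_0)u_1-\lambda(ru_1)v_0+\lambda(ru_0)v_1+\lambda(r)s.
\end{equation}
Computing the trace of $w\in W$ in these bases gives
\begin{equation}\label{trace}
0=\Tr(w)=2\lambda\big(w(u_0v_1-u_1v_0)\big).
\end{equation}
Hence the following elements of $A$ depend only on $n=i+j+k$:
$$a_n=\lambda(u_iu_ju_k),\quad b_n=\lambda(u_iu_jv_k),\quad c_n=\lambda(u_iv_jv_k),\quad d_n=\lambda(v_iv_jv_k).$$
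They form four vectors $a,b,c,d\in A^4$, indexed by $n=0,\dots,3$. We call $\sigma=(a,b,c,d)$ the \emph{spinor} of the framed algebra. Put $\beta(w,w')=\lambda(ww's)$. By \eqref{expand}, for $i,j\in\{0,1\}$ and $n=i+j$ we have
\begin{equation}\label{eqs}
\begin{aligned}
u_iu_j&=b_{n+1}u_0-b_nu_1-a_{n+1}v_0+a_nv_1+\beta(u_i,u_j),\\
u_iv_j&=c_{n+1}u_0-c_nu_1-b_{n+1}v_0+b_nv_1+\beta(u_i,v_j)+(j-i)s,\\
v_iv_j&=d_{n+1}u_0-d_nu_1-c_{n+1}v_0+c_nv_1+\beta(v_i,v_j).
\end{aligned}
\end{equation}

For $w,w'\in W$, let $L_ww'$ be the component of $ww'$ in $W$. The endomorphisms $L_w$ of $W$ are self-adjoint, and by \eqref{eqs} their matrices are linear in $\sigma$.

\begin{lemma}\label{LemBeta}
Let $(e_\alpha)$, $(e^\alpha)$ be dual bases of $W$, and $\kappa=\sum_\alpha\tr(L_{e_\alpha}L_{e^\alpha})$. Then
$$\beta(w,w')=\tfrac12\tr(L_wL_{w'})-\tfrac1{12}\kappa\langle w,w'\rangle.$$
\end{lemma}

\begin{proof}
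We have $ww'=\beta(w,w')+L_ww'+\langle w,w'\rangle s$, so
$$\lambda(w_1w_2w_3w_4)=\langle L_{w_1}w_2,L_{w_3}w_4\rangle+\langle w_1,w_2\rangle\beta(w_3,w_4)+\langle w_3,w_4\rangle\beta(w_1,w_2).$$
Apply this to $(e_\alpha,e^\alpha,w,w')$ and to $(w,e_\alpha,w',e^\alpha)$, and sum over $\alpha$. By \eqref{trace}, $\sum L_{e_\alpha}e^\alpha=0$. Writing $\beta_0=\sum\beta(e_\alpha,e^\alpha)$, we get
$$4\beta(w,w')+\beta_0\langle w,w'\rangle=\tr(L_wL_{w'})+2\beta(w,w').$$
Taking $(w,w')=(e_\alpha,e^\alpha)$ and summing again gives $\kappa=6\beta_0$.
\end{proof}

For any $\sigma\in A^{16}$, let $R_\sigma$ be the quotient of $A[u_0,u_1,v_0,v_1,s]$ by the ten equations \eqref{eqs}, with $\beta$ defined by Lemma \ref{LemBeta}. Eliminating $s$ leaves nine equations, with leading terms
$$u_iu_j,\quad v_iv_j,\quad u_0v_0,\quad u_1v_1,\quad u_0v_1+u_1v_0.$$
Every cubic monomial is divisible by some $u_iu_j$ or $v_iv_j$. Therefore $R_\sigma$ is spanned over $A$ by $1,u_0,u_1,v_0,v_1,s$.

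We use the row vectors
$$B=(b_3,-3b_2,3b_1,-b_0),\qquad C=(c_3,-3c_2,3c_1,-c_0),$$
and write $[ad]_{ij}=a_id_j-a_jd_i$, and similarly for other pairs of vectors. Consider the system
\begin{equation}\label{spin}
\begin{gathered}
Ba=Ca=Bd=Cd=0,\\
[ad]_{ij}=[BC]_{kl}\quad\text{for all even permutations $(i,j,k,l)$ of $(0,1,2,3)$.}
\end{gathered}
\end{equation}
The second line says that $\det(a,d,\cdot,\cdot)=B\wedge C$. So the system is invariant under the action
$$(a,d,B,C)\mapsto(ga,gd,Bg^{-1},Cg^{-1}),\qquad g\in\mathrm{SL}_4(\C).$$
This action need not preserve the isomorphism class of $R_\sigma$. We use it only to solve \eqref{spin}.

\begin{theorem}[compare \cite{Dias}]\label{ThmSix}
The spinor $\sigma$ of a framed algebra $R$ satisfies \eqref{spin}, and $R\cong R_\sigma$.

Conversely, suppose that $A$ is reduced and $\sigma\in A^{16}$ satisfies \eqref{spin}. Then $R_\sigma$ is free with basis $1,u_0,u_1,v_0,v_1,s$. With $\lambda$ the coefficient of $s$, it is a framed algebra with spinor $\sigma$.
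\end{theorem}

\begin{proof}
The natural map $R_\sigma\to R$ sends six generators to a basis, so it is an isomorphism.

Let $t\in\C$ and $w_i=u_i+tv_i$. Then $\lambda(w_iw_j)=0$ and
$$\lambda(w_iw_ju_k)=p_{i+j+k},\qquad\lambda(w_iw_jv_k)=q_{i+j+k},$$
where $p=a+2tb+t^2c$ and $q=b+2tc+t^2d$. From \eqref{expand},
$$\langle w_0^2,w_1^2\rangle=p_0q_3-p_1q_2+p_2q_1-p_3q_0,\qquad
\langle w_0w_1,w_0w_1\rangle=2p_1q_2-2p_2q_1.$$
Both are equal to $\lambda(w_0^2w_1^2)$. Hence $\omega(p,q)=0$, where $\omega(p,q)=[pq]_{03}-3[pq]_{12}$. The coefficients of the powers of $t$ give
\begin{equation}\label{rows}
\omega(a,b)=\omega(a,c)=\omega(b,d)=\omega(c,d)=0,\qquad\omega(a,d)+3\omega(b,c)=0.
\end{equation}
The first four of these equations form the first line of \eqref{spin}.

Exchanging $u_1$ and $v_0$ gives another frame, and transposes the $4\times4$ matrix with rows $a,b,c,d$. So the columns of this matrix also satisfy \eqref{rows}:
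\begin{gather*}
[ad]_{ij}=3[bc]_{ij}\quad\text{for }ij=01,02,13,23,\\
[ad]_{03}-3[bc]_{03}+3[ad]_{12}-9[bc]_{12}=0.
\end{gather*}
The last equation of \eqref{rows} reads $[ad]_{03}+3[bc]_{03}-3[ad]_{12}-9[bc]_{12}=0$. Adding and subtracting, we get $[ad]_{03}=9[bc]_{12}$ and $[ad]_{12}=[bc]_{03}$. These six expressions for the $[ad]_{ij}$ form the second line of \eqref{spin}.

For the converse, let $\Sigma\subset\C^{16}$ be the reduced variety defined by \eqref{spin}. We claim that it is irreducible of dimension $11$. The open set $a\wedge d\neq0$ is an $\mathrm{SL}_2$-bundle over an open subset of $\C^8$, so it is enough to show that this set is dense. At a point with $a\wedge d=0$ we also have $B\wedge C=0$. Then $a,d$ are multiples of a vector $e\neq0$, and $B,C$ are multiples of a row vector $\varphi\neq0$, and we can choose these with $\varphi e=0$. Complete them to a solution $(a,d,B,C)=(e,e',\varphi,\varphi')$ with $e\wedge e'\neq0$. For $2\times2$ matrices $g,h$ with $\det g=\det h$, the point $\big((e,e')g,(\varphi,\varphi')h\big)$ lies in $\Sigma$, and the given point is of this form. The quadric $\det g=\det h$ is irreducible, and $\det g\neq0$ at its general point. This proves the claim.

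Now take the algebra $\C^6$ and $\lambda(r)=\sum\lambda_ir_i$, with all $\lambda_i\neq0$ and $\sum\lambda_i=0$. The space $\ker\lambda\cap\ker\Tr$ is the orthogonal complement of the nondegenerate plane spanned by $1$ and $(1/\lambda_i)_i$. So the frames form a torsor under $\mathrm O_4$, and we get a family of framed algebras of dimension $5+6=11$. The spinor determines the framed algebra up to isomorphism, and $\Aut(\C^6)$ is finite. Hence the spinors of this family are dense in $\Sigma$.

It suffices to prove the converse for $A=\C[\Sigma]$ and the tautological $\sigma$, since the general case follows by base change. The surjection $A^6\to R_\sigma$ is an isomorphism at a dense set of points of $\Sigma$, so it is injective. The required values of $\lambda$ and $\Tr$, including the Gram matrix of the basis, are identities between elements of $A$. They hold on the same dense set, hence everywhere.
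\end{proof}

\section{The equations}\label{Equations}

From now on $A=\C[x_0,x_1,y]$, with $\deg x_i=1$ and $\deg y=2$. We have
$$\dim A_n=2,\ 4,\ 6,\ 9,\ 12,\ 16\qquad\text{for }n=1,\dots,6.$$
Let $\M_f\subset\M$ be the set of surfaces such that the base locus of $|K_X|$ on the canonical model contains a curve. This section deals with the other surfaces.

A \emph{marking} of the canonical ring $R$ consists of:
\begin{itemize}
\item a system of parameters $x_0,x_1\in R_1$, $y\in R_2$, which makes $R$ an $A$-algebra;
\item a structure of framed algebra with $\deg\lambda=-5$, $u_i\in R_2$ and $v_i\in R_3$.
\end{itemize}
The spinor of a marking lies in the reduced affine variety
$$P=\left\{(a,b,c,d)\in A_1^4\times A_2^4\times A_3^4\times A_4^4\ \text{ satisfying \eqref{spin}}\right\}.$$
For $\sigma\in P$ the ring $R_\sigma$ is graded, and $X_\sigma=\Proj R_\sigma$ is cut out in $\PP(1,1,2,2,2,3,3)$ by three equations in each of the degrees $4,5,6$.

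\begin{proposition}\label{PropMark}
There is an open subset $P^0\subset P$ such that $\sigma\mapsto X_\sigma$ defines a morphism $\pi:P^0\to\M$ with image $\M\setminus\M_f$. The fibre over a surface of the image consists of the spinors of its markings, and has dimension $16$.
\end{proposition}

\begin{proof}
By Theorem \ref{ThmSix}, the rings $R_\sigma$ form a flat family over $P$. They have the Hilbert series of Section \ref{Known} (1). The form $\lambda$ gives $\operatorname{Hom}_A(R_\sigma,A)\cong R_\sigma(5)$, and $\omega_A=A(-4)$. So $R_\sigma$ is Gorenstein with canonical module $R_\sigma(1)$.

Let $P^0$ be the set where $\C^*$ acts freely on $\Spec R_\sigma$ away from the vertex and $X_\sigma$ has at most rational double points. It is open. For $\sigma\in P^0$ the sheaf $\OO(1)=\omega_{X_\sigma}$ is invertible and ample, with section ring $R_\sigma$. Thus $X_\sigma$ is a canonical model with $p_g=2$ and $K^2=3$. The locus $x_0=x_1=0$ is finite, so $X_\sigma\notin\M_f$. The points of $P^0$ are therefore exactly the spinors of marked canonical rings.

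Now let $X\notin\M_f$, and choose a basis $x_0,x_1$ of $R_1$. By Section \ref{Known} (2), a general $y\in R_2$ completes it to a system of parameters. By (1), $R$ is then free over $A$ with basis in degrees $0,2,2,3,3,5$. The $R$-module $\operatorname{Hom}_A(R,A)$ has a generator $\lambda$ of degree $-5$, unique up to a scalar.

Write $\Tr=\langle\cdot,e\rangle$ with $e\in R_5$. Since $\langle1,1\rangle=0$ and $\langle1,e\rangle=6$, the module $W=\ker\lambda\cap\ker\Tr$ is an orthogonal direct summand of $R$. It is free with basis in degrees $2,2,3,3$. Choose any basis $u_0,u_1$ of $W_2$. Then $\langle u_i,u_j\rangle=0$ for degree reasons, and by unimodularity there are $v_j\in W_3$ with $\langle u_i,v_j\rangle=j-i$. Adding elements of $A_1W_2$ to the $v_j$, we arrange that $\langle v_i,v_j\rangle=0$. The remaining freedom is $v_j\mapsto v_j+\ell u_j$, with $\ell\in A_1$ independent of $j$.

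So markings exist, and they form a variety of dimension $4+6+1+4+2=17$. Two markings have the same spinor if and only if they differ by a graded automorphism of $R$. These automorphisms act freely on markings, and form a group of dimension $1$ because $\Aut(X)$ is finite.
\end{proof}

Define the \emph{rank} of $\sigma\in P$ to be the dimension of the span of $a_0,\dots,a_3$ in $A_1$. Let $P_r\subset P$ be the locus of rank $r$, for $r=0,1,2$. Put $P_r^0=P_r\cap P^0$ and $\M_r=\pi(P_r^0)$.

\begin{lemma}\label{LemRank}
The rank depends only on the graded ring $R=R_\sigma$. Consequently $\dim\M_r=\dim P_r^0-16$ if $P_r^0\neq\emptyset$.
\end{lemma}

\begin{proof}
Let $\m=R_1R$. The space $(R/\m^2)_4$ has basis $y^2,yu_0,yu_1$ and the four $x_iv_j$. By \eqref{eqs}, the image of $R_2\cdot R_2$ in it meets
$$(\m/\m^2)_4=R_1\otimes(R/\m)_3$$
in the span of the elements $a_nv_1-a_{n+1}v_0$, $n=0,1,2$. The $a_n$ span the smallest subspace $U\subset R_1$ such that $U\otimes(R/\m)_3$ contains this intersection. This proves the first assertion, and the second follows from Proposition \ref{PropMark}.
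\end{proof}

\subsection{Solving the system}

\begin{proposition}\label{PropStrata}
The variety $P_2$ is irreducible and rational of dimension $40$. Up to the action of $\mathrm{SL}_4$, its points are given by
\begin{equation}\label{solution}
\begin{gathered}
a=(x_0,x_1,0,0),\quad B=(-x_1\ell,x_0\ell,B_2,B_3),\quad C=(-x_1m,x_0m,C_2,C_3),\\
d_2=mB_3-\ell C_3,\qquad d_3=\ell C_2-mB_2,\qquad x_0d_1-x_1d_0=B_2C_3-B_3C_2,
\end{gathered}
\end{equation}
where $\ell\in A_1$, $m,B_2,B_3\in A_2$ and $C_2,C_3\in A_3$ are arbitrary.

The varieties $P_1^0$ and $P_0^0$ have dimension at most $39$.
\end{proposition}

\begin{proof}
We consider each rank separately.\\

\noindent{\bf Case 1: rank 2}\\
Here $a=x_0e_0+x_1e_1$ with $e_0,e_1\in\C^4$ independent. Locally on this $8$-dimensional set we can complete $e_0,e_1$ to a basis of determinant $1$. So the map $\sigma\mapsto a$ is Zariski locally trivial, and it suffices to describe the fibre over $a=(x_0,x_1,0,0)$.

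The equations $Ba=Ca=0$ give the stated form of $B$ and $C$. The equations for $[ad]_{02}$, $[ad]_{03}$ and $[ad]_{01}$ give the second line of \eqref{solution}. Those for $[ad]_{12}$, $[ad]_{13}$ and $[ad]_{23}$ then hold. So do the last two, because
$$Bd=\ell\,([ad]_{01}-[BC]_{23})=0,\qquad Cd=m\,([ad]_{01}-[BC]_{23})=0.$$
The map $A_4^2\to A_5$, $(d_0,d_1)\mapsto x_0d_1-x_1d_0$, is surjective with kernel $A_3\cdot(x_0,x_1)$. Hence the fibre is an affine space of dimension $2+12+12+6=32$.\\

\noindent{\bf Case 2: rank 1}\\
Now $a$ depends on $5$ parameters. After a linear change of $x_0,x_1$ we can take $a=(x_0,0,0,0)$. Then $B_0=C_0=0$, and $x_0d_1,x_0d_2,x_0d_3$ are, up to sign, the $2\times2$ minors of the matrix with rows $(B_1,B_2,B_3)$ and $(C_1,C_2,C_3)$. So $d_1,d_2,d_3$ are determined by $B$ and $C$, while $d_0$ gives $9$ parameters.

Modulo $x_0$ these two rows have the form $B'$ and $x_1C'$, where $B',C'$ are triples of linear forms in $x_1^2$ and $y$. They satisfy $B'\wedge C'=0$. Therefore either $B',C'$ are linearly dependent over $\C$, which gives $7$ parameters, or both are multiples of one constant vector, which gives $2+2+2=6$. The parts of $B$ and $C$ divisible by $x_0$ give $6$ and $12$ parameters. The total is at most $5+9+7+6+12=39$.\\

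\noindent{\bf Case 3: rank 0}\\
Let $\sigma\in P_0^0$, and let $\rho$ be the dimension of the span of the entries of $B$. We claim that $\rho\geq2$. Since $a=0$, the equations \eqref{eqs} show that $A\oplus Au_0\oplus Au_1$ is a subring of the domain $R_\sigma$. Its fraction field is a cubic extension of that of $A$.

Acting by the same element of $\mathrm{SL}_2$ on $(u_0,u_1)$ and $(v_0,v_1)$ gives another frame. If the new $u_0$ is $pu_0+p'u_1$, the new $b_0$ is
$$b_0p^3+3b_1p^2p'+3b_2pp'^2+b_3p'^3.$$
If $\rho\leq1$, we can make this vanish. Then $u_0^2=b_1u_0+\beta(u_0,u_0)$, so the cubic extension contains an element of degree $2$. This contradiction proves the claim.

We now use the equations $B\wedge C=0$ and $Bd=0$. The vector $d$ lies in a space of dimension $36$, and there are three possibilities.
\begin{itemize}
\item The entries of $B$ are coprime and $\rho=4$. Then $C\in A_1B$, and $d\mapsto Bd$ maps onto $A_6$. This gives at most $16+2+20=38$ parameters.
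\item The entries of $B$ are coprime and $\rho\leq3$. Then $B$ depends on at most $15$ parameters, and $C\in A_1B$. The span of the entries contains two coprime elements, so $d\mapsto Bd$ has rank at least $2\dim A_4-\dim A_2=14$. This gives at most $15+2+22=39$.
\item The entries of $B$ have a common factor. As $\rho\geq2$, we have $B=\ell B'$, where $\ell\in A_1$ and the entries of $B'$ span $A_1$. Then $C\in A_2B'$, and $d\mapsto B'd$ maps onto $A_5$. This gives at most $9+4+24=37$.\qedhere
\end{itemize}
\end{proof}

\section{The moduli space}

We first bound the family left out of Section \ref{Equations}.

\begin{proposition}\label{PropFixed}
The set $\M_f$ has dimension at most $23$.
\end{proposition}

\begin{proof}
For $S\in\M_f$ write $|K_S|=|F|+Z$, where $Z$ is the fixed part. Then $K_SZ>0$, so $1\leq K_SF\leq2$. The index theorem gives $0\leq3F^2\leq(K_SF)^2$, and $F^2\equiv K_SF\pmod2$. Thus $F^2=0$ and $K_SF=2$. As $q=0$ and $h^0(F)=2$, the pencil $|F|$ is a genus $2$ fibration $f:S\to\PP^1$.

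In the notation of Section \ref{Known} (5), we have $\deg V_1=4$ and $\deg\tau=3$. The bundle $f_*\omega_S=V_1(-2)$ has degree $0$, and $h^0(V_1(-3))=h^0(Z)=1$. Hence $V_1=\OO(3)\oplus\OO(1)$. Put
$$E=f_*\omega_S^{\otimes2}=V_2(-4),\qquad G=\mathcal A_6(-14).$$
Then $E$ has rank $3$ and degree $3$, and we have $Q\in H^0(S^2E)$ and $w\in\PP H^0(G)$. The sequence
$$0\to E(-2)\xrightarrow{\ Q\ }(S^3E)(-2)\to G\to0$$
gives $\chi(G)=20$.

Suppose that $E$ has a quotient line bundle of negative degree. Then $Q$ vanishes on the corresponding section of $\PP(E)$, so this section is the image of a curve of $S$. The tautological bundle of $\PP(E)$ pulls back to $2K_S$, so $K_S$ is negative on that curve, which is impossible. Thus the splitting type of $E$ is $(1,1,1)$, $(2,1,0)$ or $(3,0,0)$.

In the first two cases $h^1(G)\leq h^1((S^3E)(-2))\leq1$. In the third, the quotient $E\to\OO^2$ identifies the map $H^1(E(-2))\to H^1((S^3E)(-2))$ with the multiplication $\C^2\to S^3\C^2$ by the image $Q_0\in S^2\C^2$ of $Q$. We have $Q_0\neq0$, because the general conic contains no line. So this map is injective and $h^1(G)=2$. In all cases $h^0(G)\leq22$.

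The divisor $\tau$ depends on $3$ parameters. Since $V_2$ is locally free, $\xi$ is represented by a unimodular vector of $\Ext^1(\OO_\tau,S^2V_1)\cong\OO_\tau^3$, so it depends on $9-3=6$ parameters. After stratifying by $h^0(G)$, the triples $(\tau,\xi,w)$ form finitely many families of dimension at most $3+6+21=30$.

The automorphism group of $\PP(V_1)=\mathbb F_2$ has dimension $7$, and acts on the triples without changing $S$. A triple determines the double cover $S\dashrightarrow\mathbb F_2$, so every element of its stabilizer lifts to the finite group $\Aut(S)$. Hence all orbits have dimension $7$, and $\dim\M_f\leq23$.
\end{proof}

\begin{theorem}\label{ThmModuli}
The moduli space $\M$ of minimal surfaces of general type with $p_g=2$ and $K^2=3$ is irreducible of dimension $24$. It is dominated by the rational variety $P_2^0$.
\end{theorem}

\begin{proof}
We have $\M=\M_2\cup\M_1\cup\M_0\cup\M_f$. By Lemma \ref{LemRank} and Propositions \ref{PropStrata} and \ref{PropFixed}, the last three sets have dimension at most $23$. By Section \ref{Known} (3) and (4), $\M$ is non-empty and all its components have dimension at least $24$. Therefore $\M_2=\pi(P_2^0)$ is dense in $\M$. In particular $P_2^0$ is a non-empty open subset of $P_2$, so $\M_2$ is irreducible of dimension $40-16=24$.
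\end{proof}

\begin{corollary}\label{CorTop}
All minimal surfaces of general type with $p_g=2$ and $K^2=3$ are deformation equivalent, hence diffeomorphic. They are simply connected, and homeomorphic to $5\,\mathbb{CP}^2\,\#\,26\,\overline{\mathbb{CP}}{}^2$.
\end{corollary}

\begin{proof}
The space $\M$ is connected, and contains a simply connected surface by Section \ref{Known} (4). The intersection form is odd, since $K^2=3$, and has $b^+=5$ and $b^-=26$. The last assertion follows from Freedman's theorem \cite{Fre}.
\end{proof}

\section{Rationality}

For $R=R_\sigma$ we keep the notation $\m=R_1R$, and put $R'_\sigma=R/\m^2$. This is a framed algebra over $A'=A/(x_0,x_1)^2$, whose spinor is the reduction of $\sigma$. Markings of $R/\m$ and of $R/\m^2$ are defined as for $R$, with $\C[y]$ and $A'$ in place of $A$. By a \emph{scaling} of a graded ring we mean multiplication by $\zeta^n$ in each degree $n$, for some $\zeta\in\C^*$.

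\begin{lemma}\label{LemAut}
For general $\sigma\in P_2$, the ring $R_\sigma/\m$ is reduced and every graded automorphism of $R'_\sigma$ is a scaling.
\end{lemma}

\begin{proof}
Modulo $(x_0,x_1)$ we have $a=C=0$, $B=yB^*$ and $d=y^2d^*$, where $(B^*,d^*)$ lies on the irreducible $7$-dimensional quadric $B^*d^*=0$ in $\C^8$. Also $B^*a=0$ in $A_1$.

Conversely, take such a pair with $B^*\neq0$, and any $a\in A_1^4$ of rank $2$ with $B^*a=0$. Then $\det(a,d^*,\cdot,\cdot)=B^*\wedge C^*$ for some row vector $C^*$ with entries in $A_1$. Contracting with $a$ and $d^*$ gives $C^*a=C^*d^*=0$. So $a$, $B=yB^*$, $C=yC^*$, $d=y^2d^*$ define a point of $P_2$. Thus, for general $\sigma\in P_2$, the pair $(B^*,d^*)$ is general on the quadric and $a$ is general in the $6$-dimensional space $A_1\otimes\ker B^*$.

Let $\Gamma\subset\C[t_1]\times\C[t_2]\times\C[t_3]$ be the graded subring with
$$\Gamma_0=\C,\qquad\Gamma_1=0,\qquad\Gamma_3=\Big\{\sum z_it_i^3:\ \sum z_i=0\Big\},$$
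and $\Gamma_n=\bigoplus\C t_i^n$ for all other $n$. Its graded automorphisms are the maps $t_i\mapsto\zeta_it_{\nu(i)}$, where $\nu$ is a permutation and $\zeta_1^3=\zeta_2^3=\zeta_3^3\neq0$.

For $y=\sum\eta_it_i^2$ with all $\eta_i\neq0$, the ring $\Gamma$ is free over $\C[y]$ with basis in degrees $0,2,2,3,3,5$. The form of degree $-5$ given by $\lambda(\sum z_it_i^5)=\sum z_i/\eta_i$ is unimodular, because it pairs $\Gamma_2/\C y$ perfectly with $\Gamma_3$. So $\Gamma$ has a family of markings of dimension $3+1+4=8$. Their spinors fill a $7$-dimensional subset of the quadric. Therefore $R_\sigma/\m\cong\Gamma$ for general $\sigma$, and this ring is reduced.

Fix a general marking of $\Gamma$, and let $\sigma\in P_2$ reduce to its spinor. Then $\m/\m^2=R_1\otimes\Gamma$, and $(R'_\sigma)_2=\Gamma_2$ has the basis $y_i=t_i^2$. For $i\neq j$, the product $y_iy_j$ in $R'_\sigma$ lies in $R_1\otimes\Gamma_3$. So $y_1y_2y_3$ lies in $R_1\otimes t_k^5$ for every $k$, and is zero. It follows that there are $s_1,s_2,s_3\in R_1$ with
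\begin{equation}\label{first}
y_iy_j=s_k\otimes(t_i^3-t_j^3)\qquad\text{for $(i,j,k)$ a cyclic permutation of $(1,2,3)$.}
\end{equation}
The form $\lambda$ vanishes on $yR_4$. Modulo multiples of $y$, each cubic monomial in the $y_i$ is a combination of monomials divisible by some $y_iy_j$ with $i\neq j$. Hence $a$ is a linear function of $(s_1,s_2,s_3)\in A_1^3$. Since $a$ is general in a space of dimension $6=\dim A_1^3$, the triple $(s_1,s_2,s_3)$ is general. So the $s_k$ span $R_1$ and satisfy a single relation $\sum\gamma_ks_k=0$, in which the $\gamma_k^{18}$ are nonzero and distinct.

Let $\phi$ be a graded automorphism of $R'_\sigma$. After a scaling, it acts on $\Gamma$ with $\zeta_1=1$, so that all $\zeta_i^3=1$. By \eqref{first},
$$\phi(s_k)=\varepsilon_ks_{\nu(k)},\qquad\varepsilon_k=\operatorname{sgn}(\nu)(\zeta_i\zeta_j)^2.$$
The relation is preserved, so $\varepsilon_k\gamma_k=\mu\gamma_{\nu(k)}$ for some constant $\mu$. Taking the product over $k$ gives $\mu^{18}=1$. Then $\gamma_k^{18}=\gamma_{\nu(k)}^{18}$, so $\nu$ is the identity. Now the $\varepsilon_k$ are all equal, which forces $\zeta_1=\zeta_2=\zeta_3=1$.

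Thus $\phi$ is trivial on $\Gamma$ and on $R_1$, and $\phi-\mathrm{id}$ induces a derivation $\Gamma\to R_1\otimes\Gamma$. It kills $y$, because $\Gamma_1=0$. Since $\Gamma$ is torsion-free and generically \'etale over $\C[y]$, this derivation is zero.
\end{proof}

\begin{theorem}\label{ThmRational}
The moduli space $\M$ is rational.
\end{theorem}

\begin{proof}
We construct a variety $N$ parametrizing the general rings $R'_\sigma$, and show that $\M$ is birational to $N\times\mathbb A^{22}$.

Let $T=A'[u_0,u_1,v_0,v_1]$, and let $H$ be its group of graded $\C$-algebra automorphisms. This is an extension of $\mathrm{GL}_2\times\mathrm{GL}_3\times\mathrm{GL}_2$ by a vector group, so $H$-torsors over a field are trivial. Each $R'_\sigma$ is the quotient of $T$ by an ideal generated in degrees $4,5,6$, which we regard as a point of a product of Grassmannians. The $H$-orbits of these ideals are the isomorphism classes of the quotients, and the stabilizers are their groups of graded automorphisms.

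The union of the orbits coming from $P_2$ is irreducible and constructible. By Rosenlicht's theorem \cite{Ros}, it contains a dense invariant subvariety $Y$ with a geometric quotient $N=Y/H$. By Lemma \ref{LemAut}, we can assume that all stabilizers consist of the scalings. Consider the $H$-linearized line bundle on $Y$ with fibre
$$\det(R/\m)_5\otimes(\det R_1)^{-7}.$$
Scalings act on it with weight $15-14=1$. So the complement of its zero section is an $H$-torsor over the generic point of $N$, and $Y\to N$ has a rational section.

After shrinking $N$, we thus have a family of rings $R'_n$, $n\in N$, representing the isomorphism classes. A marking is chosen by linear algebra, as in Proposition \ref{PropMark}, so this can be done over the field $\C(N)$. Shrinking again, we get spinors $\sigma'_n\in(A')^{16}$ depending algebraically on $n$. They have rank $2$, by the proof of Lemma \ref{LemRank}. Put
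$$\Phi_n=\{\sigma\in P_2:\ \sigma\equiv\sigma'_n\bmod(x_0,x_1)^2\}.$$

Let $R$ be a canonical ring with $R/\m^2\cong R'_n$. Once a lift of $y$ is chosen, the marking of $R'_n$ lifts uniquely to $R$. Indeed $\lambda$ is unique up to a scalar for both rings, and reduction modulo $\m^2$ is bijective on $W_2$ and $W_3$. Hence $R\cong R_\sigma$ for some $\sigma\in\Phi_n$.

The substitutions $y\mapsto y+q(x_0,x_1)$, with $q$ a quadratic form, give an action of $\C^3$ on $\Phi_n$ which preserves the isomorphism class of $R_\sigma$. Conversely, suppose that two points of $\Phi_n$ give isomorphic graded rings. By Lemma \ref{LemAut} we can take the isomorphism to be the identity modulo $\m^2$. It then fixes $x_0,x_1$ and sends $y$ to some $y+q$. By uniqueness of the lifted marking, the two points lie in the same orbit. So the surfaces lying over $n$ correspond bijectively to the orbits of $\C^3$ in $\Phi_n\cap P^0$.

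Using an element of $\mathrm{SL}_4(\C(N))$, write the points of $\Phi_n$ in the form \eqref{solution}. Fixing $\sigma'_n$ amounts to fixing the terms of $m,B_2,B_3,C_2,C_3$ that involve $y$. The free parameters are $\ell$, the other terms of these five polynomials, and the $6$ parameters in $(d_0,d_1)$. Hence $\Phi_n$ is an affine space of dimension $2+9+8+6=25$.

One of $B_2,B_3$, say $B_2$, involves $y$. Otherwise \eqref{eqs} would give $u_iu_j\in\C y^2$ in $R/\m$. Some nonzero combination of $u_0,u_1$ would then have square zero, contradicting Lemma \ref{LemAut}. So each orbit of $\C^3$ meets the subspace $B_2\in\C y$ exactly once, and this subspace has dimension $22$.

We obtain a dominant and generically injective rational map $N\times\mathbb A^{22}\dashrightarrow\M$, which is therefore birational. By Theorem \ref{ThmModuli}, $N$ is a surface. It is dominated by the rational variety $P_2$, so it is rational by Castelnuovo's theorem.
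\end{proof}

\end{document}
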